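\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\End}{{\rm End}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\AAA}{{\mathbb A}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title[Integral Mumford-Tate and Shafarevich conjectures]{Integral Mumford-Tate and Shafarevich conjectures beyond abelian type.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Ullmo and Yafaev showed that the generalised Mumford-Tate, Isogeny and Shafarevich conjectures are equivalent at a fixed prime $l$. We show that, on any Shimura variety, an equality of ranks at one prime implies these conjectures at every prime, and the Isogeny conjecture with finite coefficients. Outside type $E_7$ it also implies an adelic open image theorem and the Shafarevich conjecture for isogenies of arbitrary degree. We prove the equality of ranks at all Hodge generic algebraic points of a large class of Shimura varieties of non-abelian type.
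\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

For an elliptic curve without complex multiplication over a number field, Serre \cite{Se} proved that the image of Galois is open in ${\rm GL}_2(\ZZ_l)$ for every $l$, and is the whole group for almost every $l$. The first assertion controls the isogenies of degree a power of $l$. The second is needed to control the whole isogeny class.

Let $(M,X)$ be a Shimura datum, $K=\prod K_l$ a neat compact open subgroup of $M(\AAA_f)$ and $x=[s,\ol 1]$ a point of ${\rm Sh}_K(M,X)$ over a number field $L$. Passing to a subdatum, we assume that $M$ is the Mumford-Tate group of $s$. Ullmo and Yafaev \cite{UY} attach to $\wt x=[s,1]$ a representation
$$\rho=(\rho_l)\colon \Gal_L=\Gal(\ol L/L)\longrightarrow K .$$
Let $H_l$ be the neutral component of the Zariski closure of the image of $\rho_l$. They prove, for a fixed $l$, that the Mumford-Tate conjecture $H_l=M_{\QQ_l}$ is equivalent to an Isogeny conjecture for all representations of $M$, and to a Shafarevich conjecture for $l$-isogenies. Our aim is to treat all primes at once.

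By a \emph{structure of Shimura type} we mean a lattice $V_\ZZ$ in a representation of $M$ such that $V_\ZZ\otimes\widehat\ZZ$ is Galois stable, with its Hodge structure and its Galois action. Two structures are isogeneous if they become isomorphic over $\QQ$. Consider the following statements.
\begin{enumerate}
\item For one prime $l$, the groups $H_l$ and $M$ have the same absolute rank.
\item (Mumford-Tate.) For every $l$ we have $H_l=M_{\QQ_l}$.
\item (Isogeny, with finite coefficients.) For every structure $V_\ZZ$, a single positive integer kills the cokernels of all the maps
$$\End_{\ZZ-HS}(V_\ZZ)\longrightarrow\End_{\Gal_L}(V_\ZZ/mV_\ZZ),\qquad m\geq1 .$$
\item (Open image.) The indices $[K_l:\rho_l(\Gal_L)]$ are finite and bounded, and $\rho(\Gal_L)$ contains the image of an open subgroup of $M^{\rm sc}(\AAA_f)$.
\item (Shafarevich.) The whole isogeny class of every structure contains only finitely many isomorphism classes.
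\end{enumerate}

\begin{teo}\label{A}
The statements {\rm (1), (2), (3)} are equivalent. The statements {\rm (4), (5)} are equivalent and imply the first three. If $M$ has no factor of type $E_7$, all five are equivalent.
\end{teo}

For data of abelian type, the passage from (1) to (2) is due to Larsen and Pink \cite{LP}, and that from (2) to (4) to Cadoret and Kret \cite{CK} and Cadoret and Moonen \cite{CM}. These results rest on Faltings' theorems for abelian varieties \cite{Fa}. The new cases are the $\QQ$-simple adjoint data of \emph{non-abelian type}. Let $\mu$ be the Hodge cocharacter. By \cite[2.3]{De}, these are the data of type $E_6$ or $E_7$, and those of type $D_n$ for which the Galois conjugates of $\mu$ mark both the vector node and a half-spin node (all three end nodes if $n=4$). For these data the $\rho_l$ are compatible, by work of Klevdal and Patrikis \cite{KP}. Statements like (3) and (4) appear as hypotheses in the work of Richard and Yafaev \cite{RY}.

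We also prove (1) in many of these cases. Call two distinct simple factors of $M^\ad_{\ol\QQ}$ \emph{twins} if there is an isomorphism between them which matches the conjugacy classes of the components of $\gamma\mu$ for every $\gamma\in\Gal_\QQ$.

\begin{teo}\label{B}
The group $H_l$ is reductive and maps onto every geometric simple factor of $M^\ad$ of non-abelian type. If $M^\ad$ has no factor of abelian type and no twins, then {\rm (1), (2), (3)} hold. If moreover it has no factor of type $E_7$, then {\rm (4)} and {\rm (5)} hold.
\end{teo}

If $M^\ad=\Res_{F/\QQ}G_0$ is $\QQ$-simple, the classes of twins all have the same size and twins have isomorphic real forms. So there are no twins when the multiplicities of the real forms of $G_0$ at the places of $F$ have no common divisor. For instance, Serre's theorem in the form (4) holds at every Hodge generic algebraic point in type $E_6$ with one non-compact place, and in mixed type $D_n$, $n\geq 5$, with $F$ of prime degree.

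We do not prove the Mumford-Tate conjecture in general: we leave open the factors of abelian type, and the case of twins. In type $E_7$ we do not prove that (2) implies (4). The one configuration that we cannot exclude there is an image contained in a minuscule parabolic subgroup modulo infinitely many primes.

The method is as follows. If the Galois image is too small, a large Galois stable set of Hecke translates of $x$ is $p$-adically close to a proper special subvariety. In deep level we construct a modular form of small height which is very small near that subvariety, and the product formula makes it vanish on the set. For fixed $l$ this contradicts a zero estimate. For varying $l$ we carry the vanishing, through a second prime, to a second special subvariety which is too large for it.

Passing from finite fields to number fields through Galois stable sets is the idea of Xie and Yang's proof of the isogeny theorem \cite{XY}. Deep covers are used to gain positivity by Ellenberg, Lawrence and Venkatesh \cite{ELV}. Our heights are in the spirit of \cite{Fa,PST}, and our use of Hodge-Tate cocharacters follows Pink \cite{Pi}. We need a weak form of Kisin's theorem on CM lifts \cite{Ki}. In non-abelian type such lifts are known for $\mu$-ordinary points \cite{BST,MY}, and general results of Lee and Madapusi are announced in \cite{MY}. We prove the form that we use.

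\subsection{Notations and conventions.}
As in \cite{UY}, the centre of $M$ has its rational points discrete in its finite adelic points. We write $M^{\rm sc}$ for the simply connected cover of the derived group. We freely shrink $K$ at finitely many primes and enlarge $L$.

In Sections 2 to 6, $G=\Res_{F/\QQ}G_0$ is a $\QQ$-simple factor of $M^\ad$ of non-abelian type, with Lie algebra $\fg$. The symbols $x,K,\rho,H_l$ then refer to $G$. For a totally real field $E\supset F$ and an $E$-group $N$ we put $N'=\Res_{E/\QQ}N$, and we write $G'=(G_{0,E})'$. The point $s$ defines a Shimura datum for $G'$. We denote by $S\subset S'$ the Shimura varieties of $G$ and $G'$ at infinite level. The stabiliser of $[s_1,g_1]$ in $G'(\AAA_f)$ is $g_1^{-1}Z_{G'}(MT(s_1))(\QQ)g_1$. In particular that of $\wt x$ is trivial. Groups attached to a point $[s_1,g_1]$ are regarded as subgroups of $G'(\AAA_f)$ through $g\mapsto g_1^{-1}gg_1$.

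The letters $c,C$ denote positive constants which may change from line to line. For $g\in G'(\QQ_q)$ we let $\|g\|$ be the larger of the norms of ${\rm Ad}\,g^{\pm1}$ with respect to a fixed lattice in $\fg'={\rm Lie}\,G'$.

\subsection{Contents of the paper}
Section 2 collects known results. Section 3 constructs special points and Section 4 the auxiliary form. Sections 5 and 6 treat the $l$-adic image and the image modulo $l$. The two theorems are proved in Section 7.

\section{Integral models and norms.}

In this section we state the results on general Shimura varieties that we use. They apply to $G$ and to $G'$, which have real rank at least two.

\smallskip
(I) (\cite{BST}, \cite[\S\S1.1--1.2]{MY}, \cite{It}.) Spread out $S_K$ together with a smooth toroidal compactification. For large $p$ we get a smooth model $\cS_K$. The prime-to-$p$ tower extends to a pro-\'etale $K^p$-torsor $\cS\to\cS_K$ with an action of $G(\AAA_f^p)$. A point has good reduction if and only if its $p$-adic representation is potentially crystalline. The $p$-adic local system extends, compatibly with this action, to an aperture, that is, a prismatic $F$-gauge with $G$-structure of type $\mu$. The completion of $\cS$ at an $\ol\FF_p$-point is the universal deformation space of its aperture. It is thereby identified with a formal completion of the integral local Shimura variety.

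\smallskip
(II) (\cite{KP,HKKP}.) For large $p$ and every closed point of the special fibre, the semisimple class in $G$ of the $l$-adic Frobenius is rational over $\QQ$, is independent of $l\neq p$, and equals that of the crystalline Frobenius. For adjoint data of abelian type the assertion on $l\ne p$ follows from \cite[2.3.1]{Ki}. The eigenvalues on $\fg$ have complex absolute value one by \cite{La}, since the local system $\fg$ is a sum of geometrically irreducible systems with trivial determinant.

\smallskip
(III) (\cite{DLLZ}, \cite[Theorem 4.2.1]{RC}.) For every $q$ and every $\iota\colon\ol\QQ\to\ol\QQ_q$, the $q$-adic local system is de Rham, with Hodge-Tate cocharacter $\iota\mu$ up to a fixed sign. The Hodge-Tate filtration defines a Hecke equivariant map from the variety of infinite level at $q$ to a flag variety. This map extends to the limit of the toroidal compactifications. Up to Tate twist, it pulls back equivariant line bundles to the canonical extensions of automorphic line bundles.

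\smallskip
Fix a neat level $K'\supset K$ for $G'$. Let $\omega$ be a power, say the $m$-th, of the canonical bundle which is very ample on the Baily-Borel compactification of $S'_{K'}$. At infinity we give it the Petersson norm.

\begin{lem}\label{norms}
{\rm (a)} Above each prime $q$ there is a norm on $\omega$ which is invariant under $K'_qG'(\AAA_f^q)$ and is within a constant factor of a model norm on the compactification. For $g\in G'(\QQ_q)$ the isomorphism $\omega_y\to\omega_{yg}$ multiplies it by $(|u|/|g^{-1}u|)^m$. Here $u\in\bigwedge\fg'\otimes\CC_q$ generates the determinant of the first step of the Hodge-Tate filtration at $y$.

{\rm (b)} If $q$ is large and $y$ has good reduction, so does $yg$. The integral lattices in $\omega_y=\omega_{yg}$ differ by a factor at most $\|g\|^C$, with $C$ independent of $q$.
\end{lem}
\begin{proof}
For (a), pull back a $K'_q$-invariant model norm from the flag variety. The comparison holds because the toroidal compactification at infinite level is quasi-compact.

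For (b), the two points have the same rational $q$-adic representation, so $yg$ has good reduction. By (I), the Kodaira-Spencer map identifies the cotangent lattice with ${\rm Fil}^1$ of the adjoint de Rham realisation of the aperture. This lattice is given by the Breuil-Kisin module, which is functorial in the Galois lattice. The two Galois lattices differ by at most $\|g\|$.
\end{proof}

\section{Special points attached to a place.}

In this section we join the reduction of $x$ to that of a special point. Let $v$ be a place of $\ol\QQ$ above a large prime $p$. Put $k=\ol\FF_p$, let $y\in\cS(k)$ be the reduction of $\wt x$, and let $\pi\in K^p$ be its Frobenius.

\begin{prop}\label{link}
There are a maximal torus $T$ of $G_0$ and a special point $\wt x_1=[s_1,g_1]$, with $s_1$ factoring through $\Res_{F/\QQ}T$, such that:
\begin{enumerate}
\item[(i)] a power of $\pi$ lies in $T(F\otimes\AAA_f^p)$;
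\item[(ii)] the reductions of $\wt x$ and $\wt x_1$ are joined by a chain of smooth projective $k$-curves mapping to $\cS$.
\end{enumerate}
\end{prop}

\begin{lem}
The point $y$ is fixed by an element $\delta\in G(\AAA_f^p)$ such that, for some prime $l'$, every power of $\delta_{l'}$ has a maximal torus as centraliser.
\end{lem}
\begin{proof}
By (II) we can choose $l'\neq p$ at which $G$ splits and the eigenvalues of $\pi_{l'}$ lie in $\QQ_{l'}$. A power of $\pi_{l'}$ then lies in a Borel subgroup $B$. Take $a=\lambda(l')$, with $\lambda$ a regular cocharacter of $B$, and take $K_{l'}$ with an Iwahori decomposition, such that $a^{-1}(K_{l'}\cap B)a\subset K_{l'}$.

The images in $\cS_K$ of the points $ya^j$, $j\geq0$, are rational over one finite field, so two of them coincide. This gives $\delta$, with $\delta_{l'}$ conjugate to an element of $K_{l'}a^jK_{l'}$ for some $j>0$. The $m$-th power of this double coset is that of $a^{jm}$. So the valuations of the eigenvalues of $\delta_{l'}$ are given by the regular cocharacter $j\lambda$.
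\end{proof}

We shall repeatedly replace $\delta$ by a power.

\begin{lem}\label{fixed}
Let $\wt Z\subset\cS_k$ be closed, irreducible and pointwise fixed by $\delta$. Its image $Z$ in $\cS_K$ is proper, and the Newton point is constant on $Z$.
\end{lem}
\begin{proof}
The pointwise stabiliser of $\wt Z$ is discrete. It is normalised by the compact monodromy group in $K^p$ of the normalisation of $Z$, taken over a finite field of definition. So an open subgroup of the monodromy group centralises $\delta$. By \cite[1.3.8]{WII} the geometric monodromy at $l'$ is finite.

On a curve meeting the toroidal boundary, local monodromy is a non-trivial unipotent element, by Abhyankar's lemma and the strict convexity of the cones. Hence $Z$ is proper. On a finite cover of $Z$ all the $l'$-adic Frobenius elements are powers of one element. By (II) the Newton point is constant.
\end{proof}

Let $b$ be the $G$-isocrystal of $y$, let $J$ be its automorphism group, and let $\mathcal X=X_\mu(b)$ be the affine Deligne-Lusztig variety, with base point $o$. The element $\delta$ induces an element $\delta_p\in J(\QQ_p)$ fixing $o$. Say that $\xi\in\mathcal X(k)$ is \emph{attained} if there is a point $y'$, joined to $y$ by a chain of sets $\wt Z$ as above, whose $G$-Dieudonn\'e module with the action of $\delta$ is isomorphic to that of $\xi$ with the action of $\delta_p$.

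\begin{lem}\label{attained}
Every point in the connected component of $o$ in $\mathcal X^{\delta_p}$ is attained.
\end{lem}
\begin{proof}
It suffices to treat an irreducible curve $D\subset\mathcal X^{\delta_p}$ containing an attained point. Take a branch ${\rm Spec}\,A\to D$ at that point, with $A=k[[t^{1/p^\infty}]]$. By (I) it gives a $\delta$-fixed map ${\rm Spec}\,A\to\cS$ inducing the same $G$-Dieudonn\'e module. Let $\wt Z$ be the closure of its image.

The Newton point being constant, the trivialisations of the isocrystal form a $J(\QQ_p)$-torsor on the perfection of $Z$ \cite[Theorem I.2.1]{FS}. On the normalisation this torsor has compact monodromy. It is therefore trivial on an irreducible scheme $Z_1$ integral and dominant over $\wt Z$, to which the branch lifts. Choose the trivialisation which agrees with the given one on the branch.

We get a map $Z_1\to\mathcal X$ under which $\delta$ acts as the constant $\delta_p$. Its image is closed because $Z$ is proper, and it contains the generic point of $D$. So it contains $D$.
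\end{proof}

\begin{proof}[Proof of Proposition \ref{link}]
By \cite[Theorem 1.1, \S\S2.4--2.5]{CKV}, $\mathcal X$ is also the affine Deligne-Lusztig variety of a Levi subgroup $M_0\supset J$ with the following property. Write $M_0^\ad=M_1\times M_2$, where $M_1$ consists of the $\QQ_p$-simple factors on which $\mu$ is trivial. Then the elements of $J(\QQ_p)$ coming from the simply connected cover of $M_2$ preserve each connected component of $\mathcal X$. Write $\delta_p=\delta_su_1u_2$, with $\delta_s$ semisimple and $u_i$ the unipotent part in $M_i$.

We first show that $u_2=1$. Suppose that $u_2=\exp\nu$ with $\nu\ne0$. The Jacobson-Morozov theorem gives an element $a\in J(\QQ_p)$ which preserves components, commutes with $\delta_s$ and $u_1$, and satisfies $a^{-1}\nu a=p^2\nu$. Join $o$ to $ao$ by a chain $P$ of curves. The pointwise stabiliser of $P$ is open, so we may assume that it contains $\delta_s$, $u_1$ and $\exp(\ZZ_p\nu)$.

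Then $\delta_p$ fixes $\bigcup_{j\geq0}a^jP$, and all the $a^jo$ are attained. At $a^jo$ the element $\delta$ acts through $\delta_su_1\exp(p^{2j}\nu)$. Let $d$ be the rank of ${\rm Ad}\,\delta_p-1$. The rank of ${\rm Ad}(\delta_su_1)-1$ is smaller. So at these points $\bigwedge^d({\rm Ad}\,\delta-1)$ is non-zero and divisible by arbitrarily large powers of $p$. But this endomorphism is defined on the fixed locus of a Hecke correspondence at finite level. That locus is a noetherian space, on which divisibility by $p^i$ is a closed condition. This is a contradiction.

We may assume that $\delta_s$ lies in a maximal torus of $J$. By \cite[1.1.17]{KMS} (compare \cite[2.2.2--2.2.3]{Ki}), some cocharacter of this torus, conjugate to $\mu$ in $M_0$, defines an admissible filtration on $b$. It commutes with $u_1$, so $\delta_p$ fixes the filtration. The period map is an \'etale covering of the admissible locus, which is connected \cite{GL}. Hence its fibre at this filtration contains a point $z$ specialising to a point $\xi$ in the component of $o$.

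A power of $\delta_p$ fixes $z$ and a chain of curves from $o$ to $\xi$. By Lemma \ref{attained} and (I), $z$ gives a point $[s_1,g_1]$ in characteristic zero fixed by $\delta$. So $\delta$ comes from an element of $G(\QQ)$ fixing $s_1$. Its centraliser is a maximal torus $\Res_{F/\QQ}T$, through which $s_1$ factors.

As in Lemma \ref{fixed}, a power of $\pi$ centralises $\delta$, which gives (i). For each $\wt Z$ in the chain, the monodromy group in $K^p$ now has an abelian open subgroup. By the theorem of Katz and Lang \cite{KL}, applied to a smooth projective alteration of $Z$, the geometric monodromy is finite. Thus $\wt Z$ is a proper variety, and (ii) follows.
\end{proof}

Extend the base to a complete discrete valuation ring $O$ with residue field $k$ over which both points are defined. The \emph{order} of a section at a point of $\cS(k)$ is its order for the maximal ideal of the regular local ring there.

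\begin{lem}\label{chain}
Let $\varphi$ be a section of the $w$-th power of the canonical bundle at any finite level of $\cS$. If it has order at least $j$ at one end of the chain, it has order at least $cj-Cw$ at the other. The constants do not depend on the level.
\end{lem}
\begin{proof}
Treat one curve $f\colon D\to\cS$ and lift $D$ to a smooth curve $\mathcal D$ over $O$. The graph of $f$ is a regular subscheme of $\mathcal D\times\cS$ whose conormal bundle $\mathcal N$ is independent of the level. If $\varphi$ has order exactly $i$ along the graph, its leading term is a non-zero section of ${\rm Sym}^i\mathcal N$ twisted by the $w$-th power of a fixed line bundle. This section vanishes to order at most $C(i+w)$ at any point. So the order of $\varphi$ at every point of $f(D)$ lies between $i$ and $i+C(i+w)$.
\end{proof}

\section{An auxiliary modular form.}

In this section we construct the form and show how its vanishing passes from one end of a chain to the other.

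\subsection{Construction.}
Fix $E$, and one or two places as in Section 3. Fix another prime $r$, split in $E$, at which $G$ is quasi-split. Fix a set $R$ of places of $E$ above $r$, and let $G_R$ be the corresponding factor of $G'_{\QQ_r}$. We take $K'$ to be a product of local factors, neat already at an auxiliary prime, and equal above $r$ to the exponential of a small Lie lattice. Replacing $\omega$ by a power, choose cusp forms $f_0,\dots,f_d$ over the reflex field which embed $S'_{K'}$.

Let $\beta^\vee$ be the highest coroot of a rational Borel pair in a factor of $G_R$. Choose conjugates $a_1,\dots,a_t$ of the various $\beta^\vee(r)$ such that the linear forms on ${\rm Lie}\,G_R$ which ${\rm Ad}\,a_i^{-1}$ multiplies by $r^{-2}$ span the dual space. Then
$$K'(n)=\bigcap_{i\leq t,\ 0\leq j\leq n}a_i^jK'a_i^{-j}$$
lies between the principal congruence subgroups at $R$ of levels $r^{2n+C}$ and $r^{2n-C}$. If we form this intersection one term at a time, with $j$ increasing, each step has index at most some constant $C_0$.

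A \emph{monomial} is a product, over $i\le t$ and $1\le j\le n$, of the translates by $a_i^j$ of monomials of degree $C_0$ in $f_0,\dots,f_d$. There are at most $e^{Cn}$ of them. They are sections of $\omega^w$ of level $K'(n)$, with $w=C_0tn$. A \emph{small form} is a combination of monomials with coefficients $0,\pm1$.

Call $z\in S'$ \emph{free} if its stabiliser meets $K'G_R(\QQ_r)$ trivially. The monomials then span all functions on the fibre $zK'/K'(n)$. Indeed, at each step the at most $C_0$ points above a given one have distinct images under the new translation, so they can be interpolated in degree $C_0$.

For $\theta\in G'(\AAA_f^p)$, let $\varphi^\theta$ be the pull-back of a form $\varphi$ to $S$ by $z\mapsto z\theta$. By Lemma \ref{norms}(a) there is $C_1$ such that $p^{C_1n}\varphi^\theta$ is integral on $\cS$ for every integral combination $\varphi$ of monomials. By the order of $\varphi^\theta$ at a point of $\cS(k)$ we mean the order of this multiple. No good model of $S'$ at $p$ is needed.

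From now on constants are independent of $n$ and of a further prime $l$, distinct from those above. For a subgroup $N$ of $G_{0,E}$, let $d(N)$ be the dimension of the image of $N'\cdot G$ in $G_R$.

\begin{prop}\label{aux}
Let $\wt x_1,T$ be as in Proposition \ref{link}. Let $N\subset G_{0,E}$ be semisimple and normalised by $T$, and let $b_0\in(NT)'(\QQ_l)$. Let $\Xi$ be a subset of the fibre of a free point, with $|\Xi|\geq c\,r^{2n(d(N)+1)}$.

There is $\epsilon>0$ such that, for large $n$, some small form $\varphi$ is not identically zero on $\Xi$ and has the following property. For all $\theta\in N'(\QQ_l)b_0K_r$, the order of $\varphi^\theta$ at the reduction of $\wt x_1$ is at least $j=\lfloor e^{\epsilon n}\rfloor$.
\end{prop}
\begin{proof}
Put $K_N=N'(\AAA_f)\cap b_0K'b_0^{-1}$ and
$$Y=N'(\QQ)\backslash N'(\RR)s_1\times N'(\AAA_f)/K_N .$$
Translation by $b_0$ maps $Y$ to $S'_{K'}$. Since $(NT)'$ has finite class number, this map belongs to a finite list independent of $b_0$. The points of $\Sigma=\wt x_1N'(\AAA_f)b_0K_r$, taken at level $K'(n)$, lie on the image of a finite \'etale cover $Y_n$ of $Y$ of degree
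$$|K_{N,r}K_rK'(n)/K'(n)|\leq Cr^{2nd(N)} .$$

Vanishing to order $j$ along this image imposes at most $Cr^{2nd(N)}(w+j)^C$ linear conditions. To see this, take a smooth compactification $\ol Y$ mapping to a toroidal compactification of $S'_{K'}$, and normalise it in $Y_n$. The leading term, of order $i$, of a form is a section of ${\rm Sym}^i\Omega^1_{S'}(\log)\otimes\omega^w$. It is regular at the boundary, because logarithmic vector fields preserve regular functions on Kummer covers. Embed the pull-backs of $\Omega^1_{S'}(\log)$ and $\omega$ in sums of copies of a very ample bundle $A$ on $\ol Y$. It remains to use the bound $h^0(A^m)\leq CD(m+1)^{\dim Y}$ on a normal cover of degree $D$, which follows by taking hyperplane sections.

Galois acts on $\wt x_1$ through $T$, so the image of $\Sigma$ is stable under $\Gal_L$ once $L$ is large enough. Choose $|\Xi|$ monomials which are independent on $\Xi$. Their integral combinations vanishing to order $j$ on $\Sigma$ form a saturated sublattice of corank $\varrho\leq Cr^{2nd(N)}(w+j)^C$. For small $\epsilon$ we have $2^{|\Xi|}>p^{j\varrho}$. The box principle gives a non-zero combination $\varphi$, with coefficients $0,\pm1$, which is congruent modulo $p^j$ to an element of this sublattice.
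\end{proof}

\subsection{Transfer along a chain.}

\begin{prop}\label{transfer}
Let $\wt z$ be one of the two points in Proposition \ref{link}. Let $\Omega\subset G'(\QQ_l)$ and $\Theta=\Omega K_r$. Suppose that $\log l\le Cn^2$ and $\log\|b\|\leq Cn^2$ for $b\in\Omega$. Suppose also that $\wt z\Theta K'(n)$ is stable under a subgroup of $\Gal_L$ of bounded index.

Let $\varphi$ be a small form such that all the $\varphi^\theta$, $\theta\in\Theta$, have order at least $j$ at the reduction of the other point. Then they all vanish at $\wt z$ to order at least $cj/n^3-C$.
\end{prop}
\begin{proof}
Fix local coordinates and a generator of $\omega$ at the image $z\in S_K(L)$. At each place fix a polydisc around $z$, equal to the residue polydisc for almost all places. The section $\varphi^\theta$ lives on a Galois cover of $S_K$ of degree $D\leq e^{Cn^2}$, whose level differs from $K$ only at $l$ and $r$.

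We bound the logarithm of its absolute value above these polydiscs. At infinity the bound is $Cn$, since cusp forms have bounded Petersson norm. At $l$ and $r$ it is $Cn^3$, by Lemma \ref{norms}; part (b) gives the uniformity in $l$. At finitely many other primes it is $Cn$, by part (a). At all remaining primes it is $0$, by (I).

The cover splits over the whole polydisc at infinity, and at the large primes other than $l$ and $r$. At the other primes we use the theorem of Dwork and Robba \cite{DR}: an \'etale Galois cover of degree $D$ of a $q$-adic disc splits over the concentric disc $D^2$ times smaller. (At the generic point this follows by splitting the wild inertia group in steps of order $q$, and Dwork's transfer theorem carries it to the centre.) We apply it on the lines through $z$.

Let $\alpha\in\ol\QQ$ be a Taylor coefficient of degree $i$ of $\varphi^\theta$ at $\wt z$. By Cauchy's inequalities, the places contribute at most $Cn^3(i+1)$ in total to the normalised product formula for $\alpha$. A proportion at least $c$ of the conjugates of $\alpha$ are Taylor coefficients of other $\varphi^{\theta'}$ with $\theta'\in\Theta$. By Lemma \ref{chain}, these have valuation at least $cj-C(n+i)$ at $v$. So $\alpha\neq0$ forces $cj\leq Cn^3(i+1)$.
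\end{proof}

\section{The $l$-adic monodromy group.}

In this section $l$ is fixed. Let $H$ be the image of $H_l$ in a simple factor $G_\sigma$ of $G_{\ol\QQ_l}$. We enlarge $L$ so that $\rho_l$ takes its values in $H_l$.

\begin{teo}\label{onto}
We have $H=G_\sigma$.
\end{teo}

\subsection{Parabolic subgroups.}

\begin{lem}\label{irr}
The group $H$ lies in no proper parabolic subgroup. Hence it is semisimple, with finite centraliser.
\end{lem}
\begin{proof}
Otherwise, for a suitable $E$, the image of $\rho_l$ preserves the filtration $\fg'_{\geq i}$ defined by a non-trivial cocharacter $\lambda$ of $G'_{\QQ_l}$. Put $g_n=\lambda(l)^{-n}$. The groups $g_n^{-1}\rho_l(\Gal_L)g_n$ stay in a compact set, so the points $\wt xg_n$ of $S'_{K'}$ have bounded degree. Infinitely many of them are distinct, because $\wt x$ has trivial stabiliser.

Define a height on $\omega$ using Lemma \ref{norms}(a) at finitely many primes, including $l$ and the bad primes of $x$, and the model norms elsewhere. Only the places above $l$ contribute to its variation. The boundedness just noted makes their contributions uniform over Galois conjugates. Thus the height of $\wt xg_n$ is a constant times $n\sum_\tau a_\tau$, plus a bounded term. Here $\tau$ runs over the embeddings $L\to\ol\QQ_l$, and $a_\tau$ is the lowest $\lambda$-weight in the vector $u$ at $\tau$.

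We have $a_\tau=\sum_i i\,m_{i,\tau}$, where $m_{i,\tau}$ is the multiplicity of the Hodge-Tate weight $1$ in ${\rm gr}_i\fg'$. Since ${\rm gr}_i$ and ${\rm gr}_{-i}$ are dual, $a_\tau$ is the Hodge-Tate weight of $\chi=\prod_{i>0}\det({\rm gr}_i\fg')^i$. The transfer of $\chi$ to $\Gal_\QQ$ is the $(\sum a_\tau)$-th power of the cyclotomic character times a finite character. It has weight zero by (II), so $\sum a_\tau=0$.

The heights are therefore bounded. This contradicts Northcott's theorem, in the form given by Faltings \cite{Fa} for metrics with logarithmic singularities.
\end{proof}

\subsection{A zero estimate.}
The following argument is modelled on the zero estimates for algebraic groups of Masser and W\"ustholz and of Philippon.

Let $E/E_0$ be a quadratic extension of totally real fields containing $F$. Assume that every proper subfield of $E$ lies in $E_0$. Let $\fl\mid l$ be a place of $E$ which is split over $E_0$. Let $U\subset G_0(E_\fl)$ be the image of the $E_\fl$-points of a split simply connected simple group under a non-trivial homomorphism. Let $B\ni1$ be a compact generating set of $U$. We have $|B^mK'_\fl/K'_\fl|\geq ce^{cm}$, and $U$ preserves connected components.

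\begin{lem}\label{zero}
Let $f$ be a section of $\omega^w$ on the Baily-Borel compactification of $S'_{K'}$, non-zero on the component of $x$. If $f$ vanishes on $\wt xB^m$, then $m\leq C(1+\log w)$.
\end{lem}
\begin{proof}
We work over $\CC$, in the component of $\wt x$ in the tower at $\fl$ over $S'_{K'}$. Let $Y$ be a proper irreducible closed subset containing a point of $\wt xU$, and let $\Lambda$ be its stabiliser in $G_0(E_\fl)$. We first show that $\Lambda$ is compact.

The generic Mumford-Tate group of $Y$ contains $G$, so it is $G_1=\Res_{E_1/\QQ}G_0$ for an intermediate field $E_1$. Suppose that $E_1\neq E$. An element of $G'(\QQ)$ which carries a Hodge generic point of the domain of $G_1$ into that domain normalises $G_1$, hence lies in $G_1$. It follows that, up to a fixed conjugation, the elements of $\Lambda$ are $\fl$-components of elements of $G_1(\QQ_l)$ which are bounded at the other places above $l$. The components of such an element at $\fl$ and at its conjugate over $E_0$ are equal, so $\Lambda$ is bounded.

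Suppose that $E_1=E$. Then $\dim Y>0$, and the monodromy of $Y$ is Zariski dense in $G'$ by \cite{An}. By strong approximation \cite{No}, $\Lambda$ is open. If it were unbounded, it would contain the image of $G_0^{\rm sc}(E_\fl)$, by the theorem of Tits and Prasad. That group has dense orbits in the component, which is impossible.

Next we bound degrees, with respect to $\omega$. The degree of the image of $Yb$ in $S'_{K'}$ is $\delta_Y[\Lambda:\Lambda\cap bK'_\fl b^{-1}]$, with $\delta_Y$ independent of $b$. Every compact subgroup meets some conjugate of $K'_\fl$ with index at most $C$, so $\delta_Y\geq c$. The images correspond to the double cosets $\Lambda bK'_\fl$. Hence the distinct images of the $Yb$, $b\in B^i$, have total degree at least $c|B^iK'_\fl/K'_\fl|\geq ce^{ci}$, uniformly in $Y$.

Let $Z_i$ be the set of $z$ such that $f$ vanishes on $zB^i$. It is cut out by sections of $\omega^w$ at a level of index at most $C^{i+1}$. By B\'ezout's theorem, the images of its components have total degree at most $C^{i+1}w^{\dim S'}$. For $i\leq m$, let $d_i$ be the largest dimension of a component of $Z_i$ meeting $\wt xB^{m-i}$.

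Let $i\leq j\leq m$, and let $Y$ realise $d_j$. For $b\in B^{j-i}$ the set $Yb$ lies in $Z_i$ and meets $\wt xB^{m-i}$. So $d_j\leq d_i$, and in case of equality all these $Yb$ are components of $Z_i$. Comparing degrees, we get $d_j<d_i$ as soon as $j\geq C(i+1+\log w)$. This can happen at most $\dim S'$ times in succession.
\end{proof}

\begin{prop}\label{simple}
The group $H$ is simple with trivial centre.
\end{prop}
\begin{proof}
Choose a place $v$ whose Frobenius $\pi_l$ is regular in a maximal torus $T_H$ of $H_l$, and such that no non-zero weight of $T_H$ in $\fg$ sends $\pi_l$ to a root of unity. This is possible by Chebotarev's theorem. The torus $T_H$ is central in the connected centraliser of every power of $\pi_l$. So it lies in the torus given by Proposition \ref{link}.

If the assertion fails, a simple factor $H_1$ of $H$ commutes with a torsion point $z\neq1$ of $T(\ol\QQ_l)$. As $T$ is compact at all real places, $z$ is rational over a totally real field $E_0\subset\ol\QQ_l$. Enlarge $E_0$ so that $[E_0:F]\geq\dim G_0$ and $H_1$ is defined and split over the completion of $E_0$.

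Choose a totally real quadratic extension $E/E_0$ which is split at this completion, and which is ramified at exactly one place above some rational prime $q$ split in $E_0$. A subfield of $E$ not contained in $E_0$ is ramified at $q$. Above its ramified place there is a single place of $E$, of relative local degree one, so the subfield is $E$. Thus Lemma \ref{zero} applies to the group $U$ defined by $H_1$. The Galois image normalises $U$.

Let $N$ be the derived group of the connected centraliser of $z$ in $G_{0,E}$. Then $U\subset N'(\QQ_l)$ and $\dim N'+\dim G<\dim G'$. Apply Proposition \ref{aux} with $b_0=1$, with $R$ the set of all places above $r$, and with $\Xi$ the part of the fibre of $\wt x$ lying in the connected component of $\wt x$. By strong approximation this is a proportion at least $c$ of the fibre.

Apply Proposition \ref{transfer} with $\wt z=\wt x$ and with $\Omega$ the union of the conjugates of $B^{n^2}$ by the Galois image. For large $n$ it shows that $\varphi$ vanishes on $\wt xB^{n^2}$. Take the norm of $\varphi$ from the component of $\wt x$ down to level $K'$. It is non-zero, has weight at most $e^{Cn}$, and vanishes on the same set. Lemma \ref{zero} gives $n^2\leq Cn$, which is absurd.
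\end{proof}

\subsection{Proof of Theorem \ref{onto}.}
By (III), $H$ contains a conjugate of the $\sigma$-component of every Galois conjugate of $\mu$. Put $\fh={\rm Lie}\,H$.

In type $D_n$, the algebra $\fh$ acts on the standard representation $W$. It contains an element with eigenvalues $\pm1/2$, and an element with eigenvalues $1,0,\dots,0,-1$. The first shows that $W$ has no trivial constituent. As $\fh$ is simple, the second then shows that $W$ is irreducible. For the grading defined by the second we get $W^0=\fh^{-1}W^1$. Counting dimensions gives $\fh^{\pm1}=\mathfrak{so}(W)^{\pm1}$, and these spaces generate $\mathfrak{so}(W)$.

In types $E_6$ and $E_7$, fix a non-trivial such cocharacter $\mu$ of $H$. The pair $(\dim\fg_\sigma,\dim\fg_\sigma^1)$ is $(78,16)$ or $(133,27)$. Each constituent of $\fg_\sigma$ is a non-trivial representation of the adjoint group $H$, with $\mu$-weights in $\{0,\pm1\}$. In particular $\mu$ is minuscule in $H$. The dominant weights in the root lattice with this property give the following dimensions, up to $133$:
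$$
\begin{array}{ll}
A_{m-1}:& m^2-1;\ \text{also $20$ if $m=4$, and $75$ if $m=5$}\\
B_m:& \binom{2m+1}{i},\quad 1\leq i\leq m\\
C_m:& m(2m+1),\ (m-1)(2m+1)\\
D_m:& m(2m-1),\ (m+1)(2m-1)\\
E_6:& 78 .
\end{array}
$$
Suppose that $H\neq G_\sigma$. The number $78$ or $133$ is a sum of entries from one row, including $\dim\fh$. This leaves only $A_1$ in $E_6$, and $D_4$, $C_3$, $B_3$ in $E_7$. We now list the pairs $(\dim,\dim^1)$ of the possible constituents.

For $A_1$ the only pair is $(3,1)$. For $D_4$ the pairs are $(28,6)$ and $(35,10)$. For $C_3$ they are $(21,6)$ and $(14,3)$. In none of these cases can they add up to the required pair.

For $B_3$ the pairs are $(7,1)$, $(21,5)$ and $(35,10)$, and the multiplicities must be $7,4,0$. The involution ${\rm diag}(1,-1,\dots,-1)$ then has a fixed space of dimension $67$. But the symmetric subalgebras of $E_7$ have dimensions $63$, $69$ and $79$. \qed

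\section{The image modulo $l$.}

In this section we assume that $H_l=G_{\QQ_l}$ for all $l$, and we let $l$ grow. Let $\Gamma_l\subset G(\FF_l)$ be the Galois image. Let $\mathbf N_l$ be the connected group generated by the one-parameter groups through its elements of order $l$. By Nori \cite{No}, these elements generate the subgroup $\mathbf N_l(\FF_l)^+$ generated by all unipotent elements of $\mathbf N_l(\FF_l)$.

\begin{teo}\label{modl}
For large $l$, let $\mathbf N$ be the image of $\mathbf N_l$ in a geometric simple factor. Then $\mathbf N$ is normalised by a maximal torus, and its root subgroups together with their opposites generate the factor. If the type is not $E_7$, then $\mathbf N$ is the whole factor.
\end{teo}

\subsection{Two tori.}
Call a place \emph{generic} if no root of $G$, and no quotient of two distinct roots, sends its Frobenius to a root of unity. By (II) this does not depend on $l$. Let $W$ be the Weyl group of $G_0$, and let $E_0\supset F$ be any number field.

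There is a generic place whose torus $T$ is such that $\Gal_{E_0}$ acts on $X^*(T)$ through a group containing $W$. Indeed, we may assume that $E_0$ splits $G$. Take one prime split in $E_0$ for each conjugacy class of $W$. Ask that, at that prime, the Frobenius and its powers be regular in an unramified torus of that class. These are open conditions, and the Galois image in any finite product of the $G(\QQ_l)$ is open, so they can be met. By Proposition \ref{link}(i), the image of $\Gal_{E_0}$ in $W$ then meets every conjugacy class, so it is $W$.

Choose a generic place $v_1$, with special point $\wt x_1$ and torus $T_1$. The splitting field of $\Res_{F/\QQ}T_1$ is a CM field; let $E_1$ be its real subfield. Choose $v_2,\wt x_2,T_2$ as above with $E_0=E_1$, define $E_2$ likewise, and put $E=E_1E_2$. The group $\Gal_E$ acts on $X^*(T_i)$ by $\pm1$. So every symmetric root subsystem of $T_i$ defines a subgroup over $E$.

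Choose $r$ whose Frobenius in the two CM fields is complex conjugation. Then $r$ splits in $E$ and $T_2$ is anisotropic above $r$. The Galois conjugates of the cocharacter of $s_2$ span $X_*(T_2)_\QQ$, which has two consequences. First, the stabiliser of $\wt x_2$ is $T_2(E)$, so by neatness the points $\wt x_2b$, $b\in G'(\QQ_l)$, are free. Second, every simple subgroup of $G_{0,E}$ normalised by $T_2$ is non-compact at infinity.

Let $\fl\mid l$ be a place of $E$ defining the factor under study, with residue field $\kappa$. For large $l$, the roots take distinct values different from $1$ on any bounded power of the Frobenius $\pi_i$ at $v_i$ modulo $l$. Hence $T_i$ normalises ${\rm Lie}\,\mathbf N$, and therefore $\mathbf N$. Put $Q=T_1\mathbf N\subset G_{0,\kappa}$.

The image of $\Gamma_l$ in the quotient of the normaliser of $\mathbf N$ by $\mathbf N$ has order prime to $l$. By Jordan's theorem, a subgroup of bounded index commutes there with a bounded power of $\pi_1$. The centraliser of that element has the image of $T_1$ as neutral component, and boundedly many components. So a subgroup of bounded index of $\Gamma_l$ maps into $Q(\kappa)$. In particular $Q$ contains a regular element of $T_2$, hence contains $T_2$.

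\subsection{Galois stable spheres.}
Let $o$ be the vertex of the building of $G_0(E_\fl)$ fixed by $K'_\fl$, and let $\varpi$ be a uniformiser.

\begin{lem}\label{sphere}
Suppose that Theorem \ref{modl} fails at $\fl$. There are proper absolutely almost simple $E$-subgroups $N_1,N_2$ of $G_0$ of the same dimension, with $N_i$ normalised by $T_i$, and a set $\Omega\subset G_0(E_\fl)/K'_\fl$ at bounded distance from $o$, such that:
\begin{enumerate}
\item[(a)] $\Omega$ is stable under the preimage of $Q(\kappa)$ in $K'_\fl$;
\item[(b)] for each $i$, $\Omega$ is the orbit of an element $b_i\in(N_iT_i)(E_\fl)$ under a compact open subgroup of $N_i^{\rm sc}(E_\fl)$;
\item[(c)] in the building of $N_i^\ad$, this orbit is the full sphere of some non-zero cocharacter around a vertex $t\cdot o$, with $t$ in the maximal torus of $N_i^\ad$ defined by $T_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $T_1$, the root subgroups of $Q$ and their opposites generate a proper subgroup $Q^\sharp$. It is reductive. Let $\ol N$ be a simple factor of $Q^\sharp$. If $Q^\sharp$ is a torus, let $\ol N$ be the group generated by any pair of opposite root subgroups. Then $Q$ normalises $\ol N$. The roots of $\ol N$ with respect to $T_i$ define a group $N_i$ which reduces to $\ol N$.

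Let $\beta^\vee$ be the highest coroot of a Borel pair of $N_i$ over the integers of $E_\fl$, and put $b_i=\beta^\vee(\varpi)$. The sphere $K'_\fl b_iK'_\fl/K'_\fl$ does not depend on $i$. It maps equivariantly to the variety of root lines in ${\rm Lie}\,G_{0,\kappa}$, and the fibres are the orbits of the first congruence subgroup. Let $\Omega$ be the set of points above the root lines of $\ol N$. It satisfies (a). Since $\beta$ is the only root pairing to $2$ with $\beta^\vee$, the fibre through $b_i$ is an orbit of a subgroup of the root group of $\beta$. So $\Omega$ is the orbit of $b_i$ under the integral points of $N_i^{\rm sc}$. This gives (b), and (c) with $t=1$.

In the remaining case the type is $D_n$ or $E_6$ and $Q$ is not reductive. Its set of roots is not symmetric, so $T_1$ and $T_2$ split at $\fl$. A maximal parabolic subgroup containing $Q$ defines an edge $[o,o']$ which lies in the apartments of both tori. If $o'$ is not special, put $\mathbf f=\{o'\}$ and $o''=o$. If $o'$ is special, put $\mathbf f=[o,o']$ and let $o''$ be a third special vertex of an alcove containing this edge. Such a vertex exists in types $D_n$ and $E_6$.

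Let $\Omega$ be the orbit of $o''$ under the parahoric subgroup of $\mathbf f$. It satisfies (a). It is the set of points of a flag variety of one simple factor of the reductive quotient at $\mathbf f$. The gradients of the affine roots of this factor form a proper subsystem, since $\mathbf f$ is not a special vertex. They define $N_i$. The torus $T_i$ fixes a point of the flag variety, and this point is $b_io$ with $b_i\in T_i(E_\fl)$, because $G_0$ is adjoint. In the building of $N_i^\ad$, the facet $\mathbf f$ and the vertex $b_io$ project to distinct special vertices of the apartment of $T_i$. This gives (b) and (c).
\end{proof}

\subsection{Proof of Theorem \ref{modl}.}
Suppose that the theorem fails for infinitely many $l$. We may assume that $N_1$ and $N_2$ are the same for all of them. The group $N_1$ is defined over $E_1$. The group $N_2$ is not, because $W$ is transitive on the roots. So there are two embeddings $E\to\QQ_r$ which agree on $E_1$ and send $N_2$ to different subgroups $N_2^a,N_2^b$. Let $R$ consist of these two places. Then
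$$d(N_1)=\dim G_0+\dim N_1<\dim G_0+2\dim N_2-\dim(N_2^a\cap N_2^b)=d(N_2).$$

Put $n=\lfloor\sqrt{\log l}\rfloor$. For $h\in K_r$, let $Y_h$ be the connected Shimura variety of $N_2'$ through $\wt x_2b_2h$, at the level induced by $K'(n)$. Its volume is at most $e^{Cn}$. By strong approximation, its image contains $\wt x_2\nu b_2h$ for every $\nu\in(N_2^{\rm sc})'(\AAA_f)$. Let $\Xi$ be the set of these points, with $h\in K_r$ and $\nu$ in a small open subgroup of $(N_2^{\rm sc})'(\QQ_r)$. It lies in the fibre of a free point, and $|\Xi|\geq c\,r^{2nd(N_2)}$.

Apply Proposition \ref{aux} to $\wt x_1$, $N_1$, $b_1$ and $\Xi$. We obtain a small form $\varphi$ which is not identically zero on some $Y_h$. By Lemma \ref{sphere}(a), the sets $\wt x\Omega K_r$ and $\wt x_2\Omega K_r$ are stable under subgroups of $\Gal_L$ of bounded index. Proposition \ref{transfer} at $v_1$ shows that the $\varphi^\theta$, $\theta\in\Omega K_r$, vanish at $\wt x$ to order at least $ce^{\epsilon n}/n^3-C$. They have at least this order at the reduction of $\wt x$ at $v_2$. For large $l$, Proposition \ref{transfer} at $v_2$ now shows that $\varphi$ vanishes on $\wt x_2\Omega h$.

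Project the divisor of $\varphi$ on $Y_h$ to the Shimura variety of $(N_2^\ad)'$ at a fixed level. We get a hypersurface $Z$ of volume at most $e^{Cn}$ in one connected component. By Lemma \ref{sphere}(c), it contains the full image of a point under a non-trivial Hecke correspondence at $\fl$. This point belongs to a fixed finite set, by the finiteness of the class number of the torus.

On the orthogonal complement of the locally constant functions, the normalised Hecke operator has norm at most $Cl^{-c}$ \cite{COU,GMO}. Apply this to the characteristic functions of small balls. Since Hecke correspondences are local isometries, $Z$ is $l^{-c}$-dense in a fixed ball, for a smaller $c$. By Lelong's inequality, an $\eta$-dense hypersurface in a fixed ball has volume at least $c\eta^{-2}$. So $l^c\leq e^{Cn}$, which is false for large $l$. \qed

\section{Proof of the main theorems.}

We return to the notation of the introduction. By the theory of complex multiplication, Galois acts on $M^{\rm ab}$ through a surjective reciprocity morphism of tori. So $H_l$ maps onto $M^{\rm ab}$, and the Galois image has bounded index in $M^{\rm ab}(\ZZ_l)$. The Frobenius elements in $M^{\rm ab}$ are, up to a power, rational and independent of $l$. Each factor of $M^\ad$ of abelian type is, with its Galois representation, the adjoint Mumford-Tate group of an abelian variety over a number field \cite[2.3.10]{De}.

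\subsection{Proof of Theorem \ref{A}.}
The projections of $H_l$ to all factors are reductive, by \cite{Fa} and Theorem \ref{onto}. So $H_l$ is reductive.

\smallskip
(1) \emph{implies} (2). The rank of the image of $H_l$ in $M^\ad$ is the dimension of the Zariski closure of the set of semisimple Frobenius classes. By (II) it is independent of $l$, hence always maximal. The group $H_l$ maps onto each geometric simple factor, by \cite[Theorem 4.3]{LP} and Theorem \ref{onto}. Having maximal rank, it contains every root subgroup. The converse implication is trivial.

\smallskip
(2) \emph{implies} (3). Let $W_\ZZ$ be the quotient of $\End(V_\ZZ)$ by its $M$-invariants. For each $l$, the Galois invariants of $W_\ZZ\otimes\QQ_l/\ZZ_l$ are finite, by (2). It suffices to show that $W_\ZZ/l$ has no invariants for large $l$.

Choose a Frobenius $\pi$ on which no root, no quotient of distinct roots, and no non-zero weight of $W_\ZZ$ takes a root of unity as value. By (II), for large $l$ none of these values is $1$ modulo $l$. The maximal torus centralising $\pi$ modulo $l$ then normalises Nori's group $\mathbf N_l\subset M_{\FF_l}$, which is thus generated by root subgroups. Together with their opposites, these generate the derived group of $M$. For the factors of non-abelian type this is Theorem \ref{modl}, since the maximal tori normalising $\mathbf N$ are conjugate in its normaliser. For those of abelian type it follows from \cite{CM}.

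An invariant vector is fixed by $\pi$, so it has weight zero. It is also fixed by $\mathbf N_l$. For large $l$, a vector of weight zero fixed by a root subgroup is fixed by the opposite one. So the vector is $M$-invariant, hence zero.

\smallskip
(3) \emph{implies} (2). Letting $m$ run over the powers of $l$, we see that Galois and $M$ have the same commutant in every representation. A reductive subgroup is determined by its invariants, as in \cite[\S4.2]{UY}.

\smallskip
(2) \emph{implies} (4), \emph{provided that $\mathbf N_l$ is reductive for large $l$.} This proviso holds if there is no factor of type $E_7$, by Theorem \ref{modl} and \cite{CM}. By what precedes, $\mathbf N_l$ is then the derived group of $M$. Let $P_l$ be the image of $M^{\rm sc}(\ZZ_l)$. For large $l$, a closed subgroup of $M^{\rm sc}(\ZZ_l)$ which maps onto the quotient of $M^{\rm sc}(\FF_l)$ by its centre is the whole group. Applying this to commutators gives $P_l\subset\rho_l(\Gal_L)$. With the remark on $M^{\rm ab}$, this bounds the indices for large $l$. For the other $l$ the image is open by (2).

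For large $l$, the simple groups of Lie type in characteristic $l$ are not subquotients of any $K_{l'}$ with $l'\neq l$ \cite[\S6]{Se2}. By Goursat's lemma and the same lifting property, $\rho(\Gal_L)$ contains $P_l$ placed at $l$ alone. Since $K_l/P_l$ is abelian, commutators now give an open subgroup at the remaining primes.

\smallskip
(4) \emph{implies} (5). Let $A\subset\End(V_\QQ)$ be the semisimple algebra spanned by $M$, and put $A_\ZZ=A\cap\End(V_\ZZ)$. For each $l$ the Galois image spans an order in $A\otimes\QQ_l$. For large $l$, a linear form which vanishes on a subgroup of bounded index of $M(\FF_l)$ vanishes on $M_{\FF_l}$, by the Lang-Weil bound. So that order is $A_\ZZ\otimes\ZZ_l$.

These local orders are therefore the completions of a single order of $A$. The structures isogeneous to $V_\ZZ$ are the lattices in $V_\QQ$ over this order, and their isomorphisms are the module isomorphisms. The Jordan-Zassenhaus theorem gives (5).

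\smallskip
(5) \emph{implies} (4). By \cite[\S\S4.2, 5.1]{UY} it implies (2). Suppose that $\mathbf N_l$ is not reductive for infinitely many $l$. For those $l$ the Galois image on ${\rm Lie}\,M^\ad_{\FF_l}$ has a non-trivial normal $l$-subgroup, so it preserves a subspace which is not an ideal. Its preimage is a Galois stable lattice in ${\rm Lie}\,M^\ad$ which is not stable under $K_l$, but is stable under $K_{l'}$ for all $l'\neq l$. Isomorphisms commute with $M$, so these structures are pairwise non-isomorphic. This contradicts (5). Hence the proviso above holds, and (4) follows. \qed

\subsection{Proof of Theorem \ref{B}.}
The first assertion has been proved. Suppose that all factors are of non-abelian type. By Theorem \ref{onto} and Goursat's lemma, if $H_l$ does not map onto $M^\ad$, its image in the product of some two geometric factors is the graph of an isomorphism. By (III) this graph contains a conjugate of the projection of every $\gamma\mu$, so the two factors are twins. In the absence of twins we get (2), and Theorem \ref{A} gives the rest. \qed

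\end{document}
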